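\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{corollary}[te]{Corollary}
\newtheorem{pr}[te]{Proposition}
\newtheorem{de}[te]{Definition}
\newtheorem{qu}[te]{Question}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\Vc{{\mathcal V}}
\def\Tc{{\mathcal T}}
\def\Lc{{\mathcal L}}
\def\Ic{{\mathcal I}}
\def\Mf{{\mathfrak M}}
\def\mf{{\mathfrak m}}
\def\nf{{\mathfrak n}}
\def\Sf{{\mathfrak S}}
\def\Jf{{\mathfrak J}}
\def\bv{{\mathbf v}}
\def\les{\lessapprox}

\begin{document}

\begin{abstract}
We establish the Hardy--Littlewood asymptotic formula for sums of seven cubes, and lower the exponent in Hua's bound for the sixth moment of cubic Weyl sums from $7/2$ to $10/3$. Both results follow from a weak $L^{10}$ estimate, obtained from a flat decoupling for periodic functions and a new $L^4$ estimate on minor arcs.
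\end{abstract}

\title[The asymptotic formula for seven cubes]{A weak $L^{10}$ estimate for cubic Weyl sums and the asymptotic formula for seven cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $r_s(n)$ be the number of ordered representations of $n$ as a sum of $s$ positive cubes. If $N=n^{1/3}$ and
$$f_0(\alpha)=\sum_{1\le x\le N}e(\alpha x^3),$$
then $r_s(n)=\int_0^1f_0(\alpha)^se(-n\alpha)d\alpha$. The associated singular series is
$$\Sf_s(n)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}\Big(\frac{S(q,a)}{q}\Big)^se\Big(-\frac{an}q\Big),\qquad S(q,a)=\sum_{x\bmod q}e\Big(\frac{ax^3}q\Big).$$
For $s\ge 7$ it lies between two positive constants, see Chapter 4 of \cite{Vbook}. The following problem goes back to Hardy and Littlewood.

\begin{qu}[The asymptotic formula in Waring's problem for cubes]
For which $s$ is it true that, as $n\to\infty$,
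\begin{equation}
\label{HL}
r_s(n)=\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\,\Sf_s(n)\,n^{\frac s3-1}+o(n^{\frac s3-1})\;?
\end{equation}
\end{qu}

The classical input is Hua's lemma \cite{Hua} from 1938, which gives
\begin{equation}
\label{Hua}
\int_0^1|f_0|^4\lesssim_\epsilon N^{2+\epsilon},\qquad \int_0^1|f_0|^6\lesssim_\epsilon N^{\frac72+\epsilon},\qquad\int_0^1|f_0|^8\lesssim_\epsilon N^{5+\epsilon}.
\end{equation}
It implies \eqref{HL} for $s\ge 9$. In 1986, Vaughan \cite{V86} reached $s=8$ by saving a power of $\log N$ on the minor arcs, and Boklan \cite{Bok} increased the logarithmic saving. Linnik \cite{Lin} showed that $r_7(n)>0$ for large $n$, and Vaughan \cite{V89} that $r_7(n)\gtrsim n^{4/3}$. The latter result counts only representations in which some variables have a prescribed factorization. Sums restricted in this way have much better sixth moments, see \cite{W15}. Hooley \cite{Ho86} proved \eqref{HL} for $s=7$ assuming the Riemann hypothesis for a family of Hasse--Weil $L$-functions. Under such a hypothesis the sixth moment is $O_\epsilon(N^{3+\epsilon})$, see \cite{Ho97} and \cite{HB98}. To our knowledge, the case $s=7$ has not been settled unconditionally, and the exponent $7/2$ has not been lowered.

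Waring's problem is one of the main motivations for decoupling on the moment curve. For higher powers, the resolution of Vinogradov's Mean Value Theorem in \cite{W16} and \cite{BDG} reduces the number of variables needed in the asymptotic formula. Cubes have been an exception. The $L^{12}$ estimate for the twisted cubic, combined with the translation argument of \cite{W12}, bounds the twelfth moment of $f_0$ on the minor arcs by $N^{8+\epsilon}$. Interpolating with $L^4$ returns exactly the exponents in \eqref{Hua}. Finer information is provided by the small cap decouplings of \cite{DGW}. Jung \cite{Jung} proved the sharp $L^{10}$ inequality of this kind for the twisted cubic, and proposed tenth moments of exponential sums as a place to look for further progress. His theorem has since been extended to other scales in \cite{GM} and to all dimensions in \cite{JO}. These results concern integrals over full dimensional boxes, while $r_s(n)$ is an integral over a line.

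\smallskip

Our main result settles the case $s=7$.

\begin{te}
\label{te:main}
For $n\ge 2$ we have
$$r_7(n)=\frac{\Gamma(4/3)^7}{\Gamma(7/3)}\,\Sf_7(n)\,n^{\frac43}+O\big(n^{\frac43}(\log n)^{-\frac12}\big).$$
\end{te}

The same argument improves Hua's sixth moment by a power of $N$.

\begin{te}
\label{te:six}
For $N\ge2$, the number of solutions of $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ in integers $1\le x_i\le N$ is
$$\int_0^1|f_0|^6\lesssim N^{\frac{10}3}(\log N)^{-\frac13}.$$
\end{te}

\begin{corollary}
\label{co:eight}
When $s=8$, formula \eqref{HL} holds with the error term $O_\epsilon(n^{\frac53-\frac1{18}+\epsilon})$.
\end{corollary}

All three statements come from one level set estimate. We call $\omega:\R\to[0,1]$ a {\em weight} if it is smooth, supported in $[-2,2]$, and satisfies $\int|\omega'|\lesssim1$ and $|\omega^{(j)}|\lesssim_j(\log N)^j$ for all $j$. We write
$$f(\alpha)=\sum_{x\in\Z}\omega(x/N)e(\alpha x^3).$$
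The major arcs $\Mf\subset\T=\R/\Z$ consist of those $\alpha$ for which there are coprime $a,q$ with $1\le q\le N^{5/4}$ and $|q\alpha-a|\le N^{-7/4}$. The minor arcs are $\mf=\T\setminus\Mf$.

\begin{te}[Weak $L^{10}$ estimate]
\label{te:level}
There is an absolute constant $\eta>0$ such that for each weight $\omega$ and each $\lambda\ge(N/\log N)^{1/6}$ we have
$$\big|\{\alpha\in\mf:\;|f(\alpha)|\ge\lambda N^{\frac12}\}\big|\lesssim\frac{N}{\log N}\Big(\frac1{\lambda^{10}}+\frac1{N^{\frac13+\eta}\lambda^8}\Big).$$
\end{te}

Let us describe the proof. The fourth moment bounds the measure of this level set by $\lambda^{-4}$. That is enough for seven cubes when $\lambda=o(N^{1/6})$, but Weyl's inequality allows $\lambda$ to be as large as $N^{1/4}$. There are three steps in closing the gap.

The first step creates a bilinear structure. We expand $|f|^2$ as a sum over differences $h=x-x'$. We would like $h$ to have a factor of size about $N^{1/3}$, and most integers have no such factor. However, if $|f(\alpha)|\ge\lambda N^{1/2}$, positivity forces the differences divisible by $p$ to make a large contribution, for {\em every} prime $p$ up to a constant multiple of $\lambda^2$. Summing over $p$ gives a large bilinear sum over $h=2pt$, with $p$ of size about $N^{1/3}$ and $t$ of size about $N^{2/3}$. This is van der Corput's inequality in an arithmetic progression, as in \cite{HB78}. An averaged form of van der Corput's inequality was used for cubic forms in \cite{HB07}.

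In the second step the two factors exchange roles. We group the terms according to $t$, rather than the modulus $p$. The piece indexed by $t$ has period $1/t$, and different pieces are almost orthogonal. This leads to an $L^4$ decoupling, Lemma \ref{le:flat}, which is an arithmetic version of the flat decoupling in Proposition 2.4 of \cite{DGW}. As in \cite{DGW} and \cite{Jung}, we thus pass through an intermediate decomposition, and use different tools above and below it. No decoupling theorem for curved manifolds is needed.

The third step, Proposition \ref{pr:L4}, is square root cancellation in $L^4$ for the pieces, on their own minor arcs and on average over $t$. Because of the average, $t$ becomes the fifth variable of a diagonal quadratic form. We follow Kloosterman's method, in the spirit of \cite{HB96}. The sums over moduli are sums of real characters, which we control using Heath-Brown's fourth moment for quadratic $L$-functions \cite{HB95} and a count of coincidences among the values of the dual form.

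At $\lambda=N^{1/6}$ these steps give the same power of $N$ as the fourth moment. Theorem \ref{te:main} therefore depends on the factor $1/\log N$ in Theorem \ref{te:level}, and our method gives no power saving for seven cubes. To gain the logarithm we move the small prime factors of $t$ into the other variable, and apply a sieve to what remains. The idea of deciding a borderline case by sifting is taken from \cite{V86}.

\section{Notation}
\label{sec:not}

As usual $e(x)=e^{2\pi ix}$. The relation $X\lesssim Y$ means $|X|\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. We assume that $N$ is large. The number $\eta>0$ is a sufficiently small absolute constant, on which implicit constants may depend. We put
$$P=N^{\frac13},\qquad z=N^\eta.$$
We write $X\les Y$ if $X\lesssim N^{C\eta}Y$ for some $C$ independent of $\eta$. Thus powers of $z$ and of $\log N$ are $\les1$. So is the number of divisors of a nonzero integer of size $N^{O(1)}$.

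The letters $p,\varpi$ denote primes, and $\sum^*_a$ is a sum over reduced residues modulo $q$. The largest and smallest prime factors of $k$ are $p^+(k)$ and $p^-(k)$, with $p^+(1)=1$ and $p^-(1)=\infty$. A positive integer $t$ is {\em rough} if $p^-(t)>z$.

We will work with two scales $U,B$ such that
\begin{equation}
\label{UB}
N^{-\eta}P\le U\le N^\eta P,\qquad \tfrac12\le B\le z^2.
\end{equation}
They determine
$$V=UB,\qquad T=N/V,\qquad Q=NV^{\frac12}.$$
Up to factors $N^{O(\eta)}$, these three numbers equal $P$, $P^2$ and $P^{7/2}$. We let
$$\Vc=\{pb:\;U<p\le 2U,\;\;b\in\Z\cap(B,2B]\}\subset(V,4V].$$
The factorization $v=pb$ of an element of $\Vc$ is unique, and $|\Vc|\lesssim V/\log N$.

\section{A flat decoupling for periodic functions}

Two functions with periods $1/t$ and $1/t'$ share only those frequencies that are divisible by both $t$ and $t'$. The next lemma converts this observation into an $L^4$ estimate. It is important that no logarithm is lost.

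\begin{lem}[Flat decoupling]
\label{le:flat}
Let $E\subset\T$ be a union of $O(N^3)$ intervals, with $|E|\ge N^{-10}$. Let $\Tc$ be a set of at most $\tau$ integers in $[1,N]$, where $\tau|E|\lesssim1$. Assume that each integer $1\le k\le N^{20}$ has at most $\kappa$ divisors in $\Tc$, for some $\kappa\ge1$. If $g_t:\T\to[0,\infty)$ has period $1/t$ for each $t\in\Tc$, then
$$\sum_{t\in\Tc}\int_Eg_t\lesssim|E|^{\frac34}\Big(\kappa\tau^2\sum_{t\in\Tc}\|g_t\|_4^4\Big)^{\frac14}.$$
\end{lem}

\begin{proof}
Let $\psi_t(\alpha)=t^{-1}\sum_{a\bmod t}1_E(\alpha+a/t)$. Then $\int_Eg_t=\int_\T\psi_tg_t$, and
$$\|\psi_t\|_1=|E|,\qquad\|\psi_t\|_2^2=\sum_{t\mid k}|\widehat{1_E}(k)|^2.$$
We have $\widehat{1_E}(k)\lesssim N^3/|k|$. Separating the ranges $k=0$, $0<|k|\le N^{20}$ and $|k|>N^{20}$, we find
$$\sum_{t\in\Tc}\|\psi_t\|_2^2\lesssim\tau|E|^2+\kappa|E|+N^{-13}\lesssim\kappa|E|.$$
By H\"older's inequality,
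$$\sum_t\|\psi_t\|_{4/3}^{4/3}\le\Big(\sum_t\|\psi_t\|_1\Big)^{\frac23}\Big(\sum_t\|\psi_t\|_2^2\Big)^{\frac13}\lesssim\tau^{\frac23}\kappa^{\frac13}|E|.$$
Another application of H\"older's inequality, with exponents $4/3$ and $4$, gives the lemma.
\end{proof}

\section{Complete sums for a quadratic form in five variables}
\label{sec:sums}

Throughout this section and the next, $1\le d\le z^2$ is a fixed integer.

\begin{de}[The form and its dual]
\label{de:form}
For $\bv=(v_1,\dots,v_4)\in\Vc^4$, with $v_i=p_ib_i$, let
$$D=v_1^3+v_2^3-v_3^3-v_4^3.$$
If $D\ne0$, we put $(A_1,\dots,A_5)=(3v_1,3v_2,-3v_3,-3v_4,d^2D)$, $\Delta=A_1\cdots A_5$ and
$$F(x)=\sum_{i=1}^5A_ix_i^2,\qquad F^*(m)=\sum_{i=1}^5\frac{\Delta}{A_i}m_i^2.$$
\end{de}

Let $G(A,m;q)=\sum_{x\bmod q}e((Ax^2+mx)/q)$. We recall the elementary facts
\begin{equation}
\label{Gauss}
|G(A,m;q)|^2\le2q\gcd(A,q),\qquad G(A,m;q)=0\;\text{ unless }\gcd(A,q)\mid m.
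\end{equation}
For $m\in\Z^5$ we consider
$$\sigma_q(m)=q^{-3}\sideset{}{^*}\sum_{a}\;\prod_{i=1}^5G(aA_i,m_i;q).$$
By the Chinese remainder theorem and the homogeneity of $F$, this is a multiplicative function of $q$.

For a nonsquare integer $k$, let $\chi_k$ be the primitive quadratic character attached to $\Q(\sqrt k)$, and let
$$\Lc(k)=\int_\R|L(\tfrac12+\eta+iy,\chi_k)|\frac{dy}{(1+|y|)^{10}}.$$
Here $0$ counts as a square. The symbol $\sum^\dagger_q$ restricts the sum to those $q$ coprime to $p_1p_2p_3p_4$.

\begin{lem}
\label{le:moduli}
Let $1\le R\le N^2$ and $|m|\le N$.

\smallskip\noindent
(a) We have $\sum^\dagger_{q\le2R}|\sigma_q(m)|\les R$.

\smallskip\noindent
(b) Assume that $F^*(m)$ is not a square. Let $g$ be smooth and supported in $[R/2,2R]$, with $|g^{(j)}|\le R^{-j}$ for $0\le j\le10$. Then
$$\sideset{}{^\dagger}\sum_q\sigma_q(m)g(q)\les R^{\frac12}\gcd(A_5,m_5)^{\frac12}\Lc(F^*(m)).$$
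\end{lem}

\begin{proof}
Write $k=F^*(m)$ and $\sigma_q=\sigma_q(m)$. If $q$ is coprime to $p_1p_2p_3p_4$, then $\gcd(A_i,q)\le3b_i\les1$ for $i\le4$. For such $q$, \eqref{Gauss} gives
\begin{equation}
\label{crude}
|\sigma_q|\les q^{\frac12}\gcd(q,A_5,m_5)^{\frac12}.
\end{equation}
If $q=\varpi^j$ with $\varpi\nmid2\Delta$, completing squares and evaluating the Gauss sums gives
$$\sigma_q=\varepsilon_q\,q^{-\frac12}\Big(\frac\Delta q\Big)\sideset{}{^*}\sum_{a}\Big(\frac aq\Big)e\Big(-\frac{\overline{4a\Delta}\,k}q\Big).$$
The bar denotes the inverse modulo $q$, and $\varepsilon_q$ is $1$ or $i$ according as $q\equiv1$ or $3\pmod 4$. It follows that
\begin{equation}
\label{good}
\sigma_\varpi=\Big(\frac k\varpi\Big),\qquad|\sigma_{\varpi^j}|\le\varpi^{j/2},\qquad\sigma_{\varpi^j}=0\;\text{ if }j\ge2\text{ and }\varpi\nmid k.
\end{equation}
We also note that for each nonzero integer $l$ of size $N^{O(1)}$,
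\begin{equation}
\label{bad}
\sum_{q\mid l^\infty}q^{-\eta}=\prod_{\varpi\mid l}(1-\varpi^{-\eta})^{-1}\les1.
\end{equation}

For (a), it suffices to show that $\sum^\dagger|\sigma_q|q^{-1-\eta}\les1$. By \eqref{good}, the Euler product over $\varpi\nmid2\Delta$ is $O(1)$. By \eqref{crude} we have $|\sigma_q|\les q$, so the sum over $q\mid(2\Delta)^\infty$ is $\les1$ by \eqref{bad}.

For (b), we use \eqref{good} to factor the Dirichlet series $\sum^\dagger\sigma_qq^{-s}$ as
$$L(s,\chi_k)\prod_{\varpi\nmid2\Delta k}(1-\varpi^{-2s})\prod_{\varpi\mid2\Delta k}(1-\chi_k(\varpi)\varpi^{-s})\sideset{}{^\dagger}\sum_{q\mid(2\Delta k)^\infty}\sigma_qq^{-s}.$$
Since $\chi_k$ is not principal, this expression is holomorphic for $\Re s>\frac12$. By \eqref{crude} and \eqref{bad} it is $\les\gcd(A_5,m_5)^{1/2}|L(s,\chi_k)|$ for $\Re s\ge\frac12+\eta$. The Mellin transform of $g$ is $O(R^{\Re s}(1+|s|)^{-10})$ for $\frac12\le\Re s\le2$. We apply Mellin inversion on the line $\Re s=2$, and move the contour to $\Re s=\frac12+\eta$.
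\end{proof}

\section{An $L^2$ estimate along the values of the dual form}

We now average $\Lc(F^*(m))^2$ over $\bv$ and $m$. We rely on two known results. The first is Theorem 2 of \cite{HB95}.

\begin{te}[Fourth moment of quadratic $L$-functions]
\label{te:HB}
Fix $\frac12\le\sigma\le1$ and $\epsilon>0$. For $X\ge1$ and $y\in\R$ we have
$$\sum_\chi|L(\sigma+iy,\chi)|^4\lesssim_{\sigma,\epsilon}\big(X+(X(1+|y|))^{2-2\sigma}\big)(X(1+|y|))^\epsilon,$$
where $\chi$ runs over the primitive quadratic characters with conductor at most $X$.
\end{te}

If $k=k_1k_2^2$ with $k_1$ squarefree, then $\chi_k=\chi_{k_1}$ has conductor at most $4|k|/k_2^2$. Summing over $k_2$ and using H\"older's inequality in $y$, we get
\begin{equation}
\label{L4L}
\sum_{\substack{|k|\le X\\k\text{ nonsquare}}}\Lc(k)^4\lesssim X^{1+\eta}.
\end{equation}
The second result is classical, see Lemma 3.5 of \cite{VW}.

\begin{lem}[Binary forms]
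\label{le:binary}
If $a,b,c$ are nonzero integers and $X\ge 1$, then $ax^2+by^2=c$ has $O_\epsilon((|abc|X)^\epsilon)$ integer solutions with $|x|,|y|\le X$.
\end{lem}

Fix an absolute constant $C_0$ and consider the box
\begin{equation}
\label{box}
|m_1|,\dots,|m_4|\le N^{C_0\eta}P^{\frac12},\qquad|m_5|\le N^{C_0\eta}P^{\frac32}.
\end{equation}
On this box $|F^*(m)|\les P^7$. For $\bv$ with $D\ne0$, let $M(\bv)$ be the sum of $\Lc(F^*(m))^2$ over all $m$ in \eqref{box} such that $F^*(m)$ is not a square. We call such a $\bv$ {\em regular} if $p_i\nmid\Delta/A_i$ for $1\le i\le4$, and {\em irregular} otherwise.

\begin{te}
\label{te:dual}
There are $\les P^3$ irregular $\bv$. Moreover,
$$\sum_{\bv\text{ regular}}M(\bv)\les P^{\frac{35}4},\qquad\sum_{\bv\text{ irregular}}M(\bv)\les P^{\frac{37}4}.$$
\end{te}

\begin{proof}
The primes $p_i$ are larger than $3$, $d$ and all $b_j$. So if $\bv$ is irregular, then either two of the $p_i$ coincide, or $p_i\mid D$ for some $i$. The first possibility accounts for $\les P^3$ vectors. In the second, we fix $v_i$ and two other coordinates. The cube of the last coordinate is then determined modulo $p_i$, which leaves $\les1$ choices for it. This proves the first assertion.

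For fixed $\bv,m_1,\dots,m_4$, the map $m_5\mapsto F^*(m)$ is at most two-to-one. By Cauchy--Schwarz and \eqref{L4L}, the sum of $\Lc(F^*(m))^2$ over $m_5$ is $\les P^{3/4}P^{7/2}$. There are $\les P^2$ choices of $m_1,\dots,m_4$. Hence $M(\bv)\les P^{25/4}$, and the estimate for irregular $\bv$ follows.

For regular $\bv$, we fix $b_1,\dots,b_4$ and $p_2,p_3,p_4$, which can be done in $\les P^3$ ways. Let $\rho(k)$ be the number of pairs $(p_1,m)$ such that $\bv$ is regular, $m$ lies in \eqref{box} and $F^*(m)=k$. We claim that
\begin{equation}
\label{coinc}
\sum_k\rho(k)^2\les P^{\frac92}.
\end{equation}
Together with \eqref{L4L}, this gives $\sum_k\rho(k)\Lc(k)^2\les P^{9/4}P^{7/2}=P^{23/4}$, the sum being over nonsquares. This is the required bound.

To prove \eqref{coinc}, we count pairs $(p_1,m)$, $(p_1',m')$ with the same value $k$. We mark by a prime the quantities associated with the second pair. Since $p_i$ divides $\Delta/A_j$ whenever $j\ne i$, we have
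\begin{equation}
\label{cong}
\frac\Delta{A_i}m_i^2\equiv\frac{\Delta'}{A_i'}(m_i')^2\pmod{p_i},\qquad i=2,3,4.
\end{equation}
The coefficients are invertible by regularity, and $|m_i'|<p_i/2$. Thus $p_1,p_1',m_i$ leave at most two choices for $m_i'$.

If $p_1=p_1'$, then \eqref{cong} also holds for $i=1$. So there are $O(1)$ choices for $m_1',\dots,m_4'$, and then at most two for $m_5'$. The number of pairs $(p_1,m)$ is $\les P^{9/2}$, as needed.

If $p_1\ne p_1'$, we choose $p_1,p_1',m_1,\dots,m_4$ and $m_1'$, in $\les P^2\cdot P^2\cdot P^{1/2}$ ways. There remain $O(1)$ choices for $m_2',m_3',m_4'$. The last two variables satisfy
$$A_2A_3A_4\big(A_1m_5^2-A_1'(m_5')^2\big)=c,$$
where $c$ is determined by the previous choices. If $c\ne0$, there are $\les1$ solutions by Lemma \ref{le:binary}. If $c=0$, then $m_5=m_5'=0$, because $A_1/A_1'=p_1/p_1'$ is not a rational square. This proves \eqref{coinc}.
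\end{proof}

\section{A few preliminaries}

This section collects the remaining standard tools.

\subsection{Sums of two cubes}

\begin{te}[Hooley \cite{Ho80}]
\label{te:Hooley}
The equation $x_1^3+x_2^3=x_3^3+x_4^3$ has $O_\epsilon(X^{5/3+\epsilon})$ solutions in integers $1\le x_i\le X$ with $\{x_1,x_2\}\ne\{x_3,x_4\}$.
\end{te}

Splitting $f$ according to the sign of $x$, we obtain for each weight $\omega$
\begin{equation}
\label{fourth}
\int_\T|f|^4\lesssim N^2.
\end{equation}

\subsection{Sieve weights}

We call $\nu:\Z\to[0,\infty)$ a {\em majorant} if
$$\nu(t)=\sum_{d\mid t,\;1\le d\le z^2}\nu_d\qquad\text{with}\qquad\sum_d|\nu_d|\le z^2.$$
One example is $\nu\equiv1$. Another comes from Selberg's sieve, see Section 3.2 of \cite{MV}. There are real numbers $\xi_d$, $d\le z$, with $\xi_1=1$, $|\xi_d|\le1$ and $\sum\xi_d\xi_{d'}/\operatorname{lcm}(d,d')\lesssim1/\log z$. Then $\nu(t)=(\sum_{d\mid t}\xi_d)^2$ is a majorant, and
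\begin{equation}
\label{Selberg}
\nu(t)=1\;\text{ for rough }t,\qquad\sum_{|t|\le2T}\nu(t)\lesssim\frac T{\log N}.
\end{equation}

\subsection{Oscillatory integrals}

\begin{lem}
\label{le:osc}
Let $j\le5$. Let $\Phi$ be smooth and supported in $[-4,4]^j$. Assume that $\Phi$ and each of its partial derivatives is $O((\log N)^C)$, with constants depending only on the order. Let $|Z_i|\le N^{10}$ and $\mu\in\R^j$. Then
$$\int\Phi(\xi)\,e\Big(\sum_{i}(Z_i\xi_i^2-\mu_i\xi_i)\Big)d\xi\les\prod_i(1+|Z_i|)^{-\frac12}.$$
If $|\mu_i|\ge N^\eta(1+|Z_i|)$ for some $i$, the integral is $O_A(N^{-A}(1+|\mu|)^{-A})$ for each $A$.
\end{lem}

\begin{proof}
The integral of $e(Z\xi^2-\mu\xi)$ over any subinterval of $[-4,4]$ is $O((1+|Z|)^{-1/2})$. The first estimate follows by integrating by parts once in each variable. For the second, choose the largest $|\mu_i|$ among those satisfying the hypothesis, and integrate by parts repeatedly in $\xi_i$.
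\end{proof}

\subsection{The major arcs}

Let
$$I_\omega(\gamma)=\int\omega(\xi)e(\gamma\xi^3)d\xi,\qquad\Jf_s(\omega)=\int_\R I_\omega(\gamma)^se(-\gamma)d\gamma.$$
If $\omega$ is a weight or equals $\omega_0=1_{(0,1]}$, then $I_\omega(\gamma)\lesssim(1+|\gamma|)^{-1/3}$. It is classical that $\Jf_s(\omega_0)=\Gamma(4/3)^s/\Gamma(s/3)$.

\begin{lem}
\label{le:major}
Let $\omega$ be a weight or $\omega_0$. Then $\int_\Mf|f|^6\lesssim_\epsilon N^{13/4+\epsilon}$. If $n=N^3$ is an integer and $s\in\{7,8\}$, then
$$\int_\Mf f(\alpha)^se(-n\alpha)d\alpha=\Sf_s(n)\Jf_s(\omega)N^{s-3}+O_\epsilon(N^{s-3-\delta_s+\epsilon}),$$
with $\delta_7=\frac18$ and $\delta_8=\frac38$.
\end{lem}

\begin{proof}
Theorems 4.1 and 4.2 of \cite{Vbook} state that for coprime $a,q$ we have $S(q,a)\lesssim q^{2/3}$ and
$$\sum_{1\le x\le X}e\Big(\big(\frac aq+\gamma\big)x^3\Big)=\frac{S(q,a)}q\int_0^Xe(\gamma x^3)dx+O_\epsilon\big(q^{\frac12+\epsilon}(1+X^3|\gamma|)^{\frac12}\big).$$
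The arcs forming $\Mf$ are disjoint, and $|\Mf|\lesssim N^{-1/2}$. By partial summation, separately for positive and negative $x$, we have on the arc around $a/q$
$$f=f^*+O_\epsilon(N^{\frac58+\epsilon}),\qquad f^*\big(\frac aq+\gamma\big)=\frac{S(q,a)}qNI_\omega(N^3\gamma).$$
The bounds for $S$ and $I_\omega$ give $\int_\Mf|f^*|^j\lesssim N^{j-3}\log N$ for $j=6,7$. The first assertion follows, since $6\cdot\frac58-\frac12=\frac{13}4$.

Replacing $f^s$ with $(f^*)^s$ costs $O_\epsilon(N^{s-4+5/8+\epsilon}+N^{5s/8-1/2+\epsilon})$. Extending each integral in $\gamma$ to $\R$, and then the sum in $q$ to infinity, costs
$$\lesssim N^{s-3}\sum_{q\ge1}q^{1-\frac s3}\min\big(1,qN^{-\frac54}\big)^{\frac s3-1}\lesssim N^{s-3-\frac54(\frac s3-2)}.$$
All these errors are acceptable.
\end{proof}

\section{Proof of the main theorem}

\subsection{Reduction to the level set estimate}

We first show that Theorem \ref{te:level} implies the other results in the introduction. Let $\lambda_0=(N/\log N)^{1/6}$ and $s\in\{6,7\}$. We use \eqref{fourth} where $|f|\le\lambda_0N^{1/2}$, and Theorem \ref{te:level} on the dyadic level sets above this value. This gives
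\begin{equation}
\label{minor}
\int_\mf|f|^s\lesssim N^{\frac s2}\big(\lambda_0^{s-4}+N^{-\frac13-\eta}\lambda_0^{s-2}\big)\lesssim N^{\frac{2s-2}3}(\log N)^{-\frac{s-4}6}.
\end{equation}
Choose weights with $\omega_-\le\omega_0\le\omega_+$ and $\int(\omega_+-\omega_-)\lesssim1/\log N$, and let $f_\pm$ be the corresponding sums.

\begin{proof}[Proof of Theorem \ref{te:main}]
Let $N=n^{1/3}$. By orthogonality,
$$\int_\T f_-^7e(-n\alpha)d\alpha\le r_7(n)\le\int_\T f_+^7e(-n\alpha)d\alpha.$$
By Lemma \ref{le:major} and \eqref{minor}, the two integrals are $\Sf_7(n)\Jf_7(\omega_\pm)N^4+O(N^4(\log N)^{-1/2})$. Finally,
$$|I_{\omega_\pm}(\gamma)^7-I_{\omega_0}(\gamma)^7|\lesssim(\log N)^{-1}(1+|\gamma|)^{-2},$$
so $\Jf_7(\omega_\pm)=\Jf_7(\omega_0)+O(1/\log N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{te:six} and Corollary \ref{co:eight}]
By orthogonality $\int|f_0|^6\le\int|f_+|^6$. The theorem now follows from Lemma \ref{le:major} and \eqref{minor}.

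By Dirichlet's theorem, each $\alpha\in\mf$ has a reduced approximation $|\alpha-a/q|\le q^{-2}$ with $N^{5/4}<q\le N^{7/4}$. Weyl's inequality (Lemma 2.4 of \cite{Vbook}) gives $f_0(\alpha)\lesssim_\epsilon N^{3/4+\epsilon}$. Hence $\int_\mf|f_0|^8\lesssim_\epsilon N^{3/2+10/3+\epsilon}=N^{5-1/6+\epsilon}$. We combine this with Lemma \ref{le:major} for $\omega_0$.
\end{proof}

\subsection{A bilinear decomposition of the level set}

The rest of the paper is devoted to Theorem \ref{te:level}. Let $E$ be the level set in its statement. It is a union of $O(N^3)$ intervals, since $|f|^2$ is a trigonometric polynomial of degree $O(N^3)$. We set
$$U=\min\big(\lambda^2/40,\;N^{\frac13+\eta}\big),$$
which is in the range \eqref{UB}. Our goal is the inequality
\begin{equation}
\label{goal}
|E|\lesssim\frac N{U\lambda^8\log N}.
\end{equation}
We may assume that $\lambda\le5N^{1/2}$, as otherwise $E$ is empty, and hence also that $|E|\ge N^{-10}$. Since $U^3\gtrsim N/\log N$, \eqref{fourth} gives the preliminary bound
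\begin{equation}
\label{apriori}
|E|\lesssim\lambda^{-4}\lesssim U^{-2}\lesssim\frac{U\log N}N.
\end{equation}

\medskip
1. Positivity
\medskip

Let $\Omega(y,h)=\omega(y+h)\omega(y-h)$. This function is supported in $[-2,2]^2$. For $h\in\Z$ we write
$$C_h(\alpha)=\sum_{y\in\Z}\Omega\Big(\frac yN,\frac hN\Big)e\big(2\alpha h(3y^2+h^2)\big).$$
Since $(y+h)^3-(y-h)^3=2h(3y^2+h^2)$, the Cauchy--Schwarz inequality gives
$$\sum_{w\in\Z}C_{pw}(\alpha)=\sum_{r\bmod2p}\Big|\sum_{x\equiv r\bmod2p}\omega(x/N)e(\alpha x^3)\Big|^2\ge\frac{|f(\alpha)|^2}{2p}.$$
We have $C_0\le5N$ and $C_{-h}=\overline{C_h}$. So for $\alpha\in E$ and $U<p\le2U$,
$$2\Re\sum_{w\ge1}C_{pw}(\alpha)\ge\frac{\lambda^2N}{4U}-5N\ge\frac{\lambda^2N}{8U}.$$
Summing over the primes, we arrive at
\begin{equation}
\label{bilinear}
\Big|\sum_{U<p\le2U}\sum_{w\ge1}C_{pw}(\alpha)\Big|\gtrsim\frac{\lambda^2N}{\log N},\qquad\alpha\in E.
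\end{equation}

\medskip
2. Factoring $w$
\medskip

We write each $w$ as $bt$, as follows. Consider the product, with multiplicity, of the prime factors of $w$ that do not exceed $z$. If it is at most $z$, we call it $b$. The pairs obtained this way are exactly those with
\begin{equation}
\label{first}
b\le z,\qquad t\text{ rough}.
\end{equation}
Otherwise we multiply the prime factors of $w$ in nondecreasing order, and let $b$ be the first partial product exceeding $z$. Then $z<b\le z^2$, and the pairs obtained are exactly those with
\begin{equation}
\label{second}
\frac b{p^+(b)}\le z<b,\qquad p^+(b)\le z,\qquad p^+(b)\le p^-(t).
\end{equation}
Only the last condition involves both variables. When $p^+(b)\le z$, its indicator function equals
$$\int_0^1e(p^+(b)\theta)\sum_{1\le j\le\min(p^-(t),z)}e(-j\theta)\,d\theta.$$
The sum over $j$ is bounded by $\min(z,\|\theta\|^{-1})$, where $\|\theta\|$ is the distance from $\theta$ to $\Z$.

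\medskip
3. The pieces $K$
\medskip

Given a scale $B$ and complex numbers $|c_b|\le1$, we define for $t\in\Z$
$$\Theta_v(\beta,t)=\sum_{y\in\Z}\Omega\Big(\frac yN,\frac{vt}N\Big)e(3\beta vy^2),$$
\begin{equation}
\label{K}
K(\beta,t)=\sum_{v=pb\in\Vc}c_b\,e(\beta v^3t^2)\,\Theta_v(\beta,t).
\end{equation}
These functions vanish if $|t|>2T$, and
$$C_{vt}(\alpha)=e(\beta v^3t^2)\Theta_v(\beta,t)\qquad\text{with }\beta=2\alpha t.$$
We split the sums over $b$ into ranges $(B,2B]$, with $B\in\{\frac12,1,2,4,\dots\}$. Then \eqref{bilinear} shows that for each $\alpha\in E$
\begin{equation}
\label{decomp}
\begin{split}
\frac{\lambda^2N}{\log N}\lesssim{}&\sum_{B<z}\;\sum_{\substack{1\le t\le2T\\t\text{ rough}}}|K_B(2\alpha t,t)|\\
&+\int_0^1\min(z,\|\theta\|^{-1})\sum_{z/2<B<z^2}\;\sum_{1\le t\le2T}|K_{B,\theta}(2\alpha t,t)|\,d\theta.
\end{split}
\end{equation}
The two lines come from \eqref{first} and \eqref{second}. The functions $K_B$ and $K_{B,\theta}$ have the form \eqref{K}, with coefficients independent of $\alpha$ and $t$. Recall that $V,T,Q$ depend on $B$.

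\subsection{Proof of Theorem \ref{te:level}}

The minor arcs for $K$ are
$$\nf=\{\beta\in\T:\;q+Q^2|q\beta-a|>N\text{ for all coprime }a,q\text{ with }q\ge1\}.$$
We need two propositions. Both are uniform in the scales \eqref{UB} and in the coefficients $c_b$. The first says that for $\alpha\in\mf$ we can ignore those $t$ with $2\alpha t\notin\nf$.

\begin{pr}
\label{pr:major}
For each $\alpha\in\mf$ we have
$$\sum_{\substack{1\le t\le2T\\2\alpha t\notin\nf}}|K(2\alpha t,t)|\les N^{\frac54}.$$
\end{pr}

The second expresses square root cancellation. Note that $K$ has $O(NV/\log N)$ terms.

\begin{pr}
\label{pr:L4}
For each majorant $\nu$ we have
$$\sum_{t\in\Z}\nu(t)\int_\nf|K(\beta,t)|^4d\beta\lesssim\Big(\frac{NV}{\log N}\Big)^2\sum_{|t|\le2T}\nu(t)+N^{O(\eta)}P^{\frac{79}8}.$$
\end{pr}

They are proved in the last two subsections. Assuming them, we now derive \eqref{goal}.

Since $\lambda^2N\ge N^{4/3}(\log N)^{-1/3}$, Proposition \ref{pr:major} shows that \eqref{decomp} remains true if each $|K(2\alpha t,t)|$ is replaced with
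$$g_t(\alpha)=|K(2\alpha t,t)|1_\nf(2\alpha t).$$
This function has period $1/t$, and $\|g_t\|_4^4=\int_\nf|K(\beta,t)|^4d\beta$. We integrate the resulting inequality over $E$, and treat each $B$ and $\theta$ by Lemma \ref{le:flat}. Note that
$$TN^2V^2=N^3V\ge\tfrac12N^{-\eta}P^{10}.$$
For small $\eta$, the last term in Proposition \ref{pr:L4} is therefore $O(TN^2V^2(\log N)^{-3})$.

In the first line of \eqref{decomp}, $\Tc$ is the set of rough $t\le2T$. By \eqref{Selberg} we can take $\tau\sim T/\log N$, and then $\tau|E|\lesssim1$ by \eqref{apriori}. A positive integer up to $N^{20}$ has at most $20/\eta$ prime factors exceeding $z$, so we can take $\kappa=2^{20/\eta}\lesssim1$. Using Proposition \ref{pr:L4} with Selberg's majorant, we get
$$\sum_{t\in\Tc}\int_Eg_t\lesssim|E|^{\frac34}\Big(\frac{T^2}{(\log N)^2}\cdot\frac{TN^2V^2}{(\log N)^3}\Big)^{\frac14}=|E|^{\frac34}\Big(\frac{N^5}{UB(\log N)^5}\Big)^{\frac14}.$$
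The sum over $B$ is a convergent geometric series.

In the second line, $\Tc$ consists of all $1\le t\le2T$. We take $\tau=2T\lesssim N/(Uz)$, so again $\tau|E|\lesssim1$. The divisor bound allows $\kappa\lesssim z^{1/2}$. Using Proposition \ref{pr:L4} with $\nu\equiv1$, we get
$$\sum_{t\in\Tc}\int_Eg_t\lesssim|E|^{\frac34}\Big(\frac{z^{1/2}N^5}{UB}\Big)^{\frac14}\lesssim z^{-\frac18}|E|^{\frac34}\Big(\frac{N^5}U\Big)^{\frac14}.$$
The sum over $B$ and the integral in $\theta$ cost $O((\log N)^2)$, and $z^{-1/8}$ beats every power of $\log N$. Altogether,
$$\frac{\lambda^2N}{\log N}|E|\lesssim|E|^{\frac34}\Big(\frac{N^5}{U(\log N)^5}\Big)^{\frac14}.$$
This is \eqref{goal}. \qed

\subsection{Proof of Proposition \ref{pr:major}}

Suppose that $\beta=a/q+\gamma$ with $a,q$ coprime, and that
\begin{equation}
\label{height}
H/2<q+Q^2|q\beta-a|\le H
\end{equation}
for some dyadic $1\le H\le2N$. Poisson summation gives
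$$\Theta_v(\beta,t)=\frac1q\sum_{m\in\Z}G(3av,m;q)\int\Omega\Big(\frac yN,\frac{vt}N\Big)e\Big(3v\gamma y^2-\frac{my}q\Big)dy.$$
We have $vN^2\sim Q^2$. By Lemma \ref{le:osc}, each integral is $\les N(1+Q^2|\gamma|)^{-1/2}$, and it is negligible unless $|m|\les H/N\le2$. Using \eqref{Gauss} we find $\Theta_v\les N\gcd(v,q)^{1/2}H^{-1/2}$. Summing over $v\le4V$,
\begin{equation}
\label{Kmajor}
K(\beta,t)\les NVH^{-\frac12}.
\end{equation}

Next we count those $1\le t\le2T$ for which $\beta=2\alpha t$ satisfies \eqref{height} for some $a,q$. With $k=2qt$, the point $(k,a)$ lies in the parallelogram
$$|k|\le4TH,\qquad|k\alpha-a|\le HQ^{-2}.$$
Each $k$ arises from $\les1$ values of $t$. If the lattice points in this symmetric convex set span $\R^2$, their number is at most a constant multiple of its area, so it is $O(TH^2Q^{-2})$. Otherwise they are multiples of one primitive vector $(q_0,a_0)$, and we may assume $q_0\ge1$. Since $\alpha\in\mf$, either $q_0>N^{5/4}$ or $|q_0\alpha-a_0|>N^{-7/4}$. In both cases there are $O(THN^{-5/4})$ nonzero multiples, because $N^3Q^{-2}=T$.

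By \eqref{Kmajor}, the total contribution of these $t$ is
$$\les NVH^{-\frac12}\big(TH^2Q^{-2}+THN^{-\frac54}\big)=\frac{H^{3/2}}V+N^{\frac34}H^{\frac12}\les N^{\frac54}.$$
It remains to sum over the $O(\log N)$ values of $H$. \qed

\subsection{Proof of Proposition \ref{pr:L4}}

The argument has seven steps. In the first three we cover $\nf$ with arcs and isolate the diagonal, which gives the main term. In the last four we estimate the off-diagonal terms by Poisson summation in five variables. Since $|K|^4\ge0$, the arcs are allowed to overlap.

\medskip
1. Covering the minor arcs
\medskip

Let $\phi\ge0$ be smooth and supported in $[\frac12,2]$, with $\sum_R\phi(q/R)=1$ for $q\ge1$, where $R$ runs over $1,2,4,\dots$. Let
$$J_R=\{\zeta\in\R:\;N/2\le R+Q^2|\zeta|/R\le4Q\}.$$
This set is empty if $R>4Q$, and $|J_R|\lesssim R/Q$. For a family $(W_q)$ of functions on $\T$ we define
$$\Ic[W_q]=\sum_R\int_{J_R}\sum_q\frac{\phi(q/R)}{q^2}\sideset{}{^*}\sum_aW_q\Big(\frac aq+\frac\zeta{q^2}\Big)d\zeta.$$
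If $W_q=W\ge0$ does not depend on $q$, then
\begin{equation}
\label{cover}
\int_\nf W\le\Ic[W]\lesssim\int_\T W.
\end{equation}
Indeed, $\Ic[W]=\int_\T\Psi W$, where $\Psi(\beta)$ is the sum of $\phi(q/R)1_{J_R}(q(q\beta-a))$ over all $R$ and all coprime $a,q$ with $q\ge1$. If $\beta\in\nf$, Dirichlet's theorem provides a coprime pair with $N<q+Q^2|q\beta-a|\le2Q$, and this pair contributes $1$. On the other hand, each pair contributes at most $1$, and only if $q\le8Q$ and $|q\beta-a|\le8/Q$. A symmetric convex set of area $O(1)$ contains $O(1)$ primitive vectors, so $\Psi\lesssim1$.

\medskip
2. Removing the primes that divide $q$
\medskip

Let $K_q$ be the part of the sum \eqref{K} with $p\nmid q$. Only $O(1)$ primes $p>U$ divide a given $q\le8Q$. So $K-K_q$ involves $\les1$ values of $v$, and
$$|K-K_q|^4\les\sum_{v\in\Vc}|\Theta_v|^4.$$
By orthogonality and the divisor bound,
\begin{equation}
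\label{theta4}
\int_\T|\Theta_v(\beta,t)|^4d\beta\les N^2.
\end{equation}
Hence $\sum_t\nu(t)\Ic[|K-K_q|^4]\les TVN^2\les P^9$. It remains to estimate $\sum_t\nu(t)\Ic[|K_q|^4]$. We expand the fourth power as a sum over $\bv\in\Vc^4$, and let $D$ be as in Definition \ref{de:form}.

\medskip
3. The terms with $D=0$
\medskip

We bound these terms in absolute value and apply \eqref{cover}. By Theorem \ref{te:Hooley} and \eqref{theta4}, those with $\{v_1,v_2\}\ne\{v_3,v_4\}$ contribute $\les TV^{5/3}N^2\les P^{29/3}$.

The others lead to the integrals $\int_\T|\Theta_v|^2|\Theta_{v'}|^2$, with $v=pb$ and $v'=p'b'$. Such an integral is at most the number of solutions of
$$v(y_1^2-y_2^2)=v'(y_3^2-y_4^2),\qquad|y_i|\le2N.$$
Both sides vanish for $O(N^2)$ solutions. Each nonzero value of $y_1^2-y_2^2$ gives $\les1$ solutions, and if $p\ne p'$ this value is a multiple of $p'$. The sum of the integrals over $v,v'$ is therefore $O(|\Vc|^2N^2+N^{O(\eta)}PN^2)$. After summing over $t$, this becomes
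$$\lesssim\Big(\frac{NV}{\log N}\Big)^2\sum_{|t|\le2T}\nu(t)+N^{O(\eta)}P^9.$$

\medskip
4. Poisson summation when $D\ne0$
\medskip

We insert the definition of $\nu$. Since $\sum|\nu_d|\les1$ and there are $\les1$ values of $R$, we may fix $d$ and $R$. We write $t=dx_5$, and denote by $x_1,\dots,x_4$ the summation variables in the four factors $\Theta_{v_i}$. The total phase is then $\beta F(x)$, with $F$ as in Definition \ref{de:form}. The total amplitude is $\Phi(x_1/N_1,\dots,x_5/N_5)$, where
$$N_1=\dots=N_4=N,\qquad N_5=\frac Td,\qquad\Phi(\xi)=\prod_{i=1}^4\Omega\Big(\xi_i,\frac{v_i}V\xi_5\Big).$$
Note that $\Phi$ is supported in $[-2,2]^5$. It suffices to prove that
\begin{equation}
\label{off}
\int_{J_R}\sum_{\bv:\,D\ne0}|\Sigma(\bv,\zeta)|\,d\zeta\les P^{\frac{79}8},
\end{equation}
where
$$\Sigma(\bv,\zeta)=\sideset{}{^\dagger}\sum_q\frac{\phi(q/R)}{q^2}\sideset{}{^*}\sum_a\sum_{x\in\Z^5}\Phi\Big(\frac{x_1}{N_1},\dots,\frac{x_5}{N_5}\Big)e\Big(\big(\frac aq+\frac\zeta{q^2}\big)F(x)\Big).$$
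We apply Poisson summation modulo $q$, and substitute $x_i=qN_i\xi_i/R$ in the resulting integrals. This gives
$$\Sigma(\bv,\zeta)=\frac{N^4T}{dR^5}\sum_{m\in\Z^5}\sideset{}{^\dagger}\sum_q\sigma_q(m)\,q\,\phi(q/R)\,I_m(q),$$
$$I_m(q)=\int_{\R^5}\Phi\Big(\frac qR\xi\Big)e\Big(\sum_{i=1}^5\big(\frac{\zeta A_iN_i^2}{R^2}\xi_i^2-\frac{m_iN_i}R\xi_i\big)\Big)d\xi.$$
The phase in $I_m(q)$ does not depend on $q$. This was the reason for parametrizing the arcs by $\zeta/q^2$.

\medskip
5. The ranges of the dual variables
\medskip

For $\zeta\in J_R$ we put
$$Z=1+\frac{Q^2|\zeta|}{R^2},\qquad H=RZ\in[N/2,4Q],\qquad Y=1+\frac{|\zeta D|T^2}{R^2}.$$
Since $|D|T^2\lesssim V^3T^2=Q^2$, we have $Y\lesssim Z$. Only $Y$ depends on $\bv$. Differentiation in $q$ falls on the amplitude of $I_m$, so Lemma \ref{le:osc} gives
\begin{equation}
\label{deriv}
\frac{\partial^j}{\partial q^j}\big(q\,\phi(q/R)I_m(q)\big)\les R^{1-j}Z^{-2}Y^{-\frac12},\qquad0\le j\le10.
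\end{equation}
The same lemma shows that, at the cost of an error $O(N^{-100})$, we can restrict $m$ to a range of the form
\begin{equation}
\label{range}
|m_1|,\dots,|m_4|\les\frac HN,\qquad|m_5|\les\frac{RY}T.
\end{equation}
Since $Q/N=V^{1/2}$ and $Q/T=V^{3/2}$, this range is contained in the box \eqref{box}, for a suitable $C_0$. As $H\ge N/2$, there are $\les(H/N)^4$ choices of $m_1,\dots,m_4$.

We call $(\bv,m)$ {\em degenerate} if $m_5=0$ or $F^*(m)$ is a square.

\medskip
6. The degenerate terms
\medskip

Fix $\bv$ and $m_1,\dots,m_4$. Then $F^*(m)=81v_1v_2v_3v_4m_5^2+c$ for some integer $c$. If $c\ne0$, Lemma \ref{le:binary} shows that there are $\les1$ degenerate values of $m_5$. If $c=0$ and $v_1v_2v_3v_4$ is not a square, only $m_5=0$ is degenerate. If $v_1v_2v_3v_4$ is a square, the primes $p_i$ coincide in pairs. There are $\les P^2$ such $\bv$, and for each of them $\les P^{3/2}$ values of $m_5$. So the number of degenerate pairs is $\les P^4(H/N)^4$.

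By Lemma \ref{le:moduli}(a) and \eqref{deriv}, their contribution to the integrand in \eqref{off} is
$$\les\frac{N^4T}{R^5}\cdot\frac{R^2}{Z^2}\cdot P^4\Big(\frac HN\Big)^4=\frac{TP^4H^2}R.$$
Since $H\le4Q$ and $|J_R|\lesssim R/Q$, their contribution to the integral is $\les TP^4Q\les P^{19/2}$.

\medskip
7. The remaining terms and the final estimate
\medskip

Let $\mathcal W$ be either the set of regular $\bv$ or the set of irregular $\bv$. By Lemma \ref{le:moduli}(b) and \eqref{deriv}, the nondegenerate pairs with $\bv\in\mathcal W$ contribute to the integrand in \eqref{off}
\begin{equation}
\label{last}
\les\frac{N^4T}{R^5}\cdot\frac{R^{3/2}}{Z^2}\sum_{\bv\in\mathcal W}\sum_m\Big(\frac{\gcd(A_5,m_5)}Y\Big)^{\frac12}\Lc(F^*(m)).
\end{equation}
For each $X>0$ we have
$$\sum_{0<|m_5|\le X}\gcd(A_5,m_5)\le\sum_{l\mid A_5}l\cdot\frac{2X}l\les X.$$
In view of \eqref{range}, this gives
$$\sum_{\bv\in\mathcal W}\sum_{m:\,m_5\ne0}\frac{\gcd(A_5,m_5)}Y\les|\mathcal W|\Big(\frac HN\Big)^4\frac RT.$$
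By Cauchy--Schwarz and the identity $H=RZ$, the expression \eqref{last} is
$$\les\frac{N^2T^{1/2}}R\Big(|\mathcal W|\sum_{\bv\in\mathcal W}M(\bv)\Big)^{\frac12}.$$
By Theorem \ref{te:dual}, the quantity in parentheses is $\les P^{4+35/4}$ in the regular case and $\les P^{3+37/4}$ in the irregular case. Both are at most $P^{51/4}$. Integrating over $J_R$, we obtain
$$\frac{N^2T^{1/2}}QP^{\frac{51}8}\les P^{6+1-\frac72+\frac{51}8}=P^{\frac{79}8}.$$
This proves \eqref{off}. The errors $P^9$, $P^{29/3}$ and $P^{19/2}$ from the earlier steps are smaller than $P^{79/8}$, so the proof of Proposition \ref{pr:L4} is complete. \qed

\end{document}
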